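\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newcommand{\1}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

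\begin{document}

\title[Fermi gas in a critical self-generated field]{Derivation of the energy of a Fermi gas in a critical self-generated magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gas of charged fermions can lower its energy by generating a magnetic field. We determine the leading term of the ground state energy of non-interacting Pauli electrons coupled to such a field, in the semi-classical limit $h\to0$, for all values of $\kappa=\beta h$, where $\beta$ is the constant in front of the field energy. This answers a question left open by Erd\H{o}s, Fournais and Solovej, who found the asymptotics when $\kappa\to\infty$.

At fixed $\kappa$ the relevant fields are of order $1/h$, as for the Euler-Heisenberg energy. We prove that the energy becomes a local functional of the external potential $V$, uniformly in $\kappa$. We then show that this functional has a phase transition: it equals the non-magnetic Weyl term if and only if $\kappa\geq\kappa_c\|V_+\|_\infty^{1/2}$, for a universal constant $0<\kappa_c<\infty$. The finiteness of $\kappa_c$ is a Berezin-Li-Yau inequality for the Pauli operator, with the semi-classical constant and an error proportional to the field energy.
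\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Electrons carry currents and magnetic moments, so the magnetic field that they feel is partly of their own making. In the simplest description of this effect, the field is classical and the total energy is minimized with respect to both the electrons and the field~\cite{FLL,LLS}. For non-interacting electrons in an external potential $-V$, this leads to
\begin{equation}\label{eq:E}
E(\beta,h,V)=\inf_A\Big\{-\tr\Big(V-\big[\sigma\cdot(-ih\nabla+A)\big]^2\Big)_++\beta\int_{\R^3}|B|^2\Big\}.
\end{equation}
Here $B=\curl A$, $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices, the trace is over $L^2(\R^3,\C^2)$, and $x_+=\max(x,0)$. The constant $\beta$ is proportional to the inverse square of the fine structure constant.

When $h\to0$, the choice $A=0$ gives the Weyl term
\begin{equation}\label{eq:Weyl}
-\gp_0\,h^{-3}\int_{\R^3}V_+^{5/2},\qquad \gp_0:=\frac{2}{15\pi^2}.
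\end{equation}
A fixed field of the form $B(x)/h$ modifies this expression at leading order, through the pressure of the Landau levels~\cite{LSY,ES}. It costs an energy of order $\beta h^{-2}$. The competition between these two effects is therefore governed by
$$\kappa:=\beta h.$$

Erd\H{o}s, Fournais and Solovej proved in~\cite{EFS1} that $E(\beta,h,V)$ is asymptotic to~\eqref{eq:Weyl} when $h\to0$ and $\kappa\to\infty$. Further terms are known for weak couplings, in connection with the Scott correction~\cite{EFS2,EFS3,Ivrii}. For bounded $\kappa$, the article~\cite{EFS1} gives upper and lower bounds, which show that $-h^3E$ grows almost like $\kappa^{-3}$ when $\kappa\to0$. It leaves open the exact leading order, uniformly in $\kappa$ and even for a fixed $\kappa$. To our knowledge, it was not known whether $h^3E$ has a limit at fixed $\kappa$, nor whether there is any finite $\kappa$ at which Weyl's law holds. We answer both questions.

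The regime of fixed $\kappa$ is the one in which Gravejat, Lewin and S\'er\'e~\cite{GLS} derived the Euler-Heisenberg energy of Dirac's vacuum. They showed that the energy of a filled sea in a field of order $1/h$ is the integral of a local density. Their method is to localize with a continuous partition of unity, to pass in each piece to the Poincar\'e gauge, and to estimate the gauge potential only on average over the position of the piece. We apply this idea to the Fermi sea, and we obtain
\begin{equation}\label{eq:expected}
E(\beta,h,V)\underset{h\to0}{\sim}-h^{-3}\int_{\R^3}V_+(x)^{5/2}\;\gp\Big(\frac{\kappa}{\sqrt{V_+(x)}}\Big)\,dx
\end{equation}
for a universal function $\gp$. Our main result is that $\gp$ is \emph{exactly} equal to $\gp_0$ beyond a finite threshold $\kappa_c$. In other words, a three-dimensional Fermi gas of low density does not magnetize spontaneously, on any length scale.

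Two features of the problem are absent from~\cite{GLS}. First, the field is chosen by the system. It may be rough, oscillate at the Fermi wavelength, or produce zero modes~\cite{LY}. Second, there is no mass gap. An arbitrarily weak field reorganizes the spectrum near the Fermi level, which is the origin of the de Haas-van Alphen effect, and the energy is not a smooth function of the field.

The function $\gp$ and the precise statements are introduced in the next section.

\section{Main results}

\subsection{The pressure of the gas}

We use units in which $h=1$ and write
$$\Pi=-i\nabla+A,\qquad D_A=\sigma\cdot\Pi,\qquad H_A=D_A^2=\Pi^2+\sigma\cdot B.$$
For an open set $\Omega\subset\R^3$ and a real potential $U$, let
$$\cR_\Omega(U,A):=\sup\sum_i\int_\Omega\big(U|u_i|^2-|D_Au_i|^2\big),$$
where the supremum runs over the finite orthonormal families in $C^\infty_c(\Omega,\C^2)$. This is $\tr(U-H_A)_+$ with Dirichlet boundary conditions. It is gauge invariant, superadditive in $\Omega$, and lower semi-continuous in $A\in L^2_{\rm loc}$. After the change of variables $x\mapsto hx$, the energy~\eqref{eq:E} reads
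$$E(\beta,h,V)=-\cE\big(V(h\,\cdot),\beta h\big),\qquad \cE(U,\kappa):=\sup_{A\in C^\infty_c}\Big\{\cR_{\R^3}(U,A)-\kappa\int_{\R^3}|B|^2\Big\}.$$
By lower semi-continuity, allowing all $A\in\dot H^1(\R^3)$ gives the same value. The energy is finite by the following known inequality.

\begin{theorem}[Magnetic Lieb-Thirring inequality~\cite{LLS}]\label{thm:LLS}
There is a universal constant $C$ such that
$$\cR_{\R^3}(U,A)\leq C\int_{\R^3}U_+^{5/2}+C\Big(\int_{\R^3}|B|^2\Big)^{3/4}\Big(\int_{\R^3}U_+^4\Big)^{1/4}.$$
In particular, $0\leq\cE(U,\kappa)\leq C\int_{\R^3}(U_+^{5/2}+\kappa^{-3}U_+^4)$.
\end{theorem}

Let $Q_L$ be the open cube of side $L$ centered at the origin. For $\mu\geq0$ and $\kappa>0$ we set
\begin{equation}\label{eq:PL}
\cP_L(\mu,\kappa):=L^{-3}\sup_{A\in C^\infty(\overline{Q_L})}\Big\{\cR_{Q_L}(\mu,A)-\kappa\int_{Q_L}|B|^2\Big\},
\end{equation}
and we define the pressure by
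\begin{equation}\label{eq:P}
\boxed{\cP(\mu,\kappa):=\sup_{L>0}\cP_L(\mu,\kappa),\qquad \gp(\kappa):=\cP(1,\kappa).}
\end{equation}

\subsection{Derivation of the local energy}

Our first result is the precise form of~\eqref{eq:expected}.

\begin{theorem}[Semi-classical limit at all couplings]\label{thm:limit}
$(i)$ The function $\gp$ is convex and non-increasing, $\kappa^3\gp(\kappa)$ is non-decreasing, and
$$\gp_0\leq\gp(\kappa)\leq C(1+\kappa^{-3}),\qquad \cP(\mu,\kappa)=\mu^{5/2}\gp(\kappa/\sqrt\mu).$$

\noindent$(ii)$ If $V$ is continuous with compact support and $V_+\neq0$, then
$$\lim_{h\to0}\ \sup_{\beta>0}\left|\frac{h^3E(\beta,h,V)}{\int_{\R^3}\cP(V_+(x),\beta h)\,dx}+1\right|=0.$$

\noindent$(iii)$ If $V\in L^{5/2}(\R^3)\cap L^4(\R^3)$ and $\kappa_0>0$, then
$$h^3E(\beta,h,V)=-\int_{\R^3}\cP\big(V_+(x),\beta h\big)\,dx+o(1)$$
when $h\to0$, uniformly for $\beta h\geq\kappa_0$.
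\end{theorem}

Unlike the Euler-Heisenberg density, $\gp$ cannot be computed from constant fields alone. These give a lower bound on $\gp$ which grows like $\kappa^{-1}$ when $\kappa\to0$, much more slowly than the bound obtained in~\cite{EFS1} from zero modes.

\subsection{The critical coupling \& Weyl's law}

The next theorem identifies $\gp$ on a half-line.

\begin{theorem}[Absence of spontaneous magnetization]\label{thm:threshold}
There is a constant $\kappa_c$ with $5/(24\pi^2)\leq\kappa_c<\infty$ such that
$$\gp(\kappa)=\gp_0\quad\text{for }\kappa\geq\kappa_c,\qquad \gp(\kappa)>\gp_0\quad\text{for }\kappa<\kappa_c.$$
Equivalently, $\kappa_c$ is the best constant in the inequality
\begin{equation}\label{eq:BLY}
\boxed{\cR_Q(\mu,A)\leq\frac{2}{15\pi^2}\,\mu^{5/2}|Q|+\kappa_c\,\mu^{1/2}\int_Q|B|^2}
\end{equation}
for all cubes $Q$, all $\mu>0$ and all $A\in C^\infty(\overline Q,\R^3)$.
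\end{theorem}

For $A=0$, \eqref{eq:BLY} is the inequality of Berezin and Li-Yau~\cite{LiYau}. Theorem~\ref{thm:LLS} has an error term of the same nature, but a larger constant in the first term. For spinless particles, the semi-classical constant is known for constant fields~\cite{ELV}, and for arbitrary fields if one takes eigenvalue moments of order at least $3/2$~\cite{LW}. The estimate closest in spirit to~\eqref{eq:BLY} is the Lieb-Thirring inequality at positive density of Frank, Lewin, Lieb and Seiringer~\cite{FLLS}, which bounds the response of the Fermi sea to a scalar potential by its $L^2$ norm. The difficulty here is that $A$ is not controlled in $L^2$ by the field energy.

Theorems~\ref{thm:limit} and~\ref{thm:threshold} immediately give the range of validity of Weyl's law.

\begin{cor}[Weyl's law at finite coupling]\label{cor:Weyl}
Let $V\in L^{5/2}(\R^3)\cap L^4(\R^3)$ and $\kappa>0$. Then
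$$\lim_{h\to0}h^3E(\kappa/h,h,V)=-\gp_0\int_{\R^3}V_+^{5/2}$$
if and only if $\kappa\geq\kappa_c\|V_+\|_{L^\infty}^{1/2}$. Otherwise the limit exists and is strictly lower.
\end{cor}

\begin{remark}\it
Since $\sigma\cdot B$ is traceless, the energy of spinless particles is at least $E(2\beta,h,V)/2$. Weyl's law therefore also holds for them when $2\kappa\geq\kappa_c\|V_+\|_{L^\infty}^{1/2}$.
\end{remark}

\begin{remark}\it
We do not determine the value of $\kappa_c$. For $\kappa<\kappa_c$ we have no expression for $\gp(\kappa)$ other than the variational formula~\eqref{eq:P}.
\end{remark}

\subsection{Why the threshold is finite}

We describe the argument informally. Take $\mu=1$ and a periodic potential $A$. Let $y$ be the energy per unit volume that the electrons gain from the field, and let $\av{\cdot}$ denote the spatial average. Two commutator identities will give
$$y\leq\frac S4+O(\av{|B|^2}),\qquad \frac{dy}{dt}\geq2S+O(\av{|B|^2}),$$
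for a certain quantity $S\geq0$, where the derivative is taken along the \emph{backward} heat flow $\partial_tA=-\Delta A$. A gain much larger than $\av{|B|^2}$ would thus grow like $e^{8t}$. A field with small wave numbers grows much more slowly, so it cannot produce such a gain.

A mode of wave number $q$ has an energy which grows like $e^{2|q|^2t}$. The argument thus stops at $|q|=2$, the diameter of the Fermi sphere, which is where a one-dimensional gas has its Peierls instability. For large wave numbers we must use that two translates of the Fermi sphere only meet along a circle. This is where the method of~\cite{GLS} enters: in the Poincar\'e gauge, the states near the Fermi level can be compared with free waves on most balls of a given large radius.

\section{Proof of Theorem~\ref{thm:limit}}

Throughout the proof, $0<\eps<1$.

\subsubsection*{Step 1: Scaling}
A dilation in~\eqref{eq:PL} gives $\cP(\mu,\kappa)=\mu^{5/2}\gp(\kappa/\sqrt\mu)$. As a supremum of affine functions, $\cP$ is convex in $\kappa$ and in $\mu$. It is non-increasing in $\kappa$ and non-decreasing in $\mu$. Taking $A=0$ and $L\to\infty$ gives $\gp\geq\gp_0$. Finally, $\mu^{-1}\cR_Q(\mu,A)=\tr(1-H_A/\mu)_+$ is non-decreasing in $\mu$, hence so is $\mu^{-1}\cP(\mu,\mu)=\mu^{3/2}\gp(\sqrt\mu)$. Thus $\kappa^3\gp(\kappa)$ is non-decreasing, and for $t\geq1$
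\begin{equation}\label{eq:doubling}
\cP(\mu,\kappa/t)\leq t^3\cP(\mu,\kappa),\qquad t^{5/2}\cP(\mu,\kappa)\leq\cP(t\mu,\kappa)\leq t^4\cP(\mu,\kappa).
\end{equation}

\subsubsection*{Step 2: Localization}
We use a continuous partition of unity, with a weight which removes the contribution of infinity.

\begin{lemma}[Localization]\label{lem:loc}
There is a length $L=L_\eps$ with the following property. Let $U$ be bounded with compact support, let $U^*(z)=\sup_{z+Q_L}U_+$, let $K$ be a compact set outside of which $U^*=0$, and let $\vartheta(z)=2^{-\dist(z,K)/L}$. Then, for all $\kappa>0$,
$$\cE(U,\kappa)\leq\int_{\R^3}\vartheta(z)\,\cP_L\big((1+\eps)U^*(z)+\eps,\kappa\big)\,dz.$$
\end{lemma}

\begin{proof}
Choose a real $\chi\in C^\infty_c(Q_1)$ with $\int\chi^2=1$ and $\chi^2\leq1+\eps$, and let $\chi_z(x)=L^{-3/2}\chi((x-z)/L)$. We have
$$\|D_A\chi_zu\|^2\leq(1+\eps)\|\chi_zD_Au\|^2+2\eps^{-1}\|u\nabla\chi_z\|^2.$$
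Since $1/2\leq\vartheta(x)/\vartheta(z)\leq2$ on the support of $\chi_z$,
$$\int\vartheta(z)\|u\nabla\chi_z\|^2dz\leq4L^{-2}\|\nabla\chi\|^2\int\vartheta(z)\|\chi_zu\|^2dz.$$
We take $L^2=8\eps^{-2}\|\nabla\chi\|^2$ and set $\mu_z=(1+\eps)U^*(z)+\eps$. Using also $U\leq\int\vartheta(z)U^*(z)\chi_z^2\,dz$, we find
$$(1+\eps)\int\big(U|u|^2-|D_Au|^2\big)\leq\int\vartheta(z)\big(\mu_z\|\chi_zu\|^2-\|D_A\chi_zu\|^2\big)\,dz.$$
For an orthonormal family, $\sum_i|\chi_zu_i\rangle\langle\chi_zu_i|\leq(1+\eps)L^{-3}$. Hence
$$\cR_{\R^3}(U,A)\leq L^{-3}\int\vartheta(z)\,\cR_{z+Q_L}(\mu_z,A)\,dz.$$
It remains to note that $\int|B|^2\geq L^{-3}\int\vartheta(z)\int_{z+Q_L}|B|^2\,dx\,dz$.
\end{proof}

\subsubsection*{Step 3: Filling a large cube}
The fields in~\eqref{eq:PL} satisfy no boundary condition. We glue them by reflection.

\begin{lemma}[Periodic extension]\label{lem:reflect}
Let $A\in C^\infty(\overline{Q_L})$ and $\mu,\eta>0$. There is a smooth $2L\Z^3$-periodic potential $\tilde A$, with zero mean and zero divergence, such that $\av{|\curl\tilde A|^2}\leq L^{-3}\int_{Q_L}|B|^2$ and
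$$\cR_{Ln+Q_L}(\mu,\tilde A)\geq\cR_{Q_L}(\mu,A)-\eta\qquad\text{for all }n\in\Z^3.$$
\end{lemma}

\begin{proof}
Pull back the one-form $A$ by the Lipschitz map $\R^3\to\overline{Q_L}$ obtained by successive reflections in the faces. The pull-back commutes with the exterior derivative, so no current appears on the faces and the new field has the same mean square. The reflection in $x_j$ changes $D_A$ into $-\sigma_jD_A\sigma_j$, so $\cR$ has the same value on all the cubes. We then mollify, which does not increase the mean square of the field, and use lower semi-continuity. Finally we subtract a constant and a periodic gradient.
\end{proof}

Let $\cP^0_L$ be defined like $\cP_L$, but with $A\in C_c^\infty(Q_L)$. There is $N_\eps$ such that
\begin{equation}\label{eq:tiling}
\cP^0_{L'}(\mu,\kappa)\geq(1-\eps)\,\cP_L\big(\mu,(1+\eps)\kappa\big)\qquad\text{whenever }L'\geq N_\eps L.
\end{equation}
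Indeed, place in $Q_{L'}$ a block of $(n+2)^3$ period cells of $\tilde A$, with $n$ maximal, and cut $\tilde A$ off across the outer layer of cells. Since $\av{|\tilde A|^2}\leq CL^2\av{|\curl\tilde A|^2}$, the field energy is at most $8(n^3+Cn^2)\int_{Q_L}|B|^2$. The inner cells contribute at least $8n^3(\cR_{Q_L}(\mu,A)-\eta)$. This gives~\eqref{eq:tiling}.

Together with Theorem~\ref{thm:LLS}, \eqref{eq:tiling} gives $\gp(\kappa)\leq C(1+\kappa^{-3})$, which completes the proof of $(i)$. Next, we apply Lemma~\ref{lem:loc} to $U=\mu\1_{Q_{L'}}$, bound the left side from below by~\eqref{eq:tiling} with an arbitrary $L$, and let $L'\to\infty$. We obtain
$$(1-\eps)\,\cP\big(\mu,(1+\eps)\kappa\big)\leq\cP_{L_\eps}\big((1+\eps)\mu+\eps,\kappa\big).$$
Using~\eqref{eq:tiling} once more, with $L'_\eps=N_\eps L_\eps$, we conclude that
\begin{equation}\label{eq:uniform}
\cP^0_{L'_\eps}\big((1+\eps)\mu+\eps,\kappa\big)\geq(1-\eps)^2\,\cP\big(\mu,(1+\eps)^2\kappa\big)
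\end{equation}
for all $\mu\geq0$ and $\kappa>0$.

\subsubsection*{Step 4: The limit}
Let $V$ be as in $(ii)$, let $U=V(h\,\cdot)$, and let $K_0$ be a closed ball containing a neighborhood of the support of $V$. For $h$ small, independently of $\kappa$, Lemma~\ref{lem:loc} with $K=K_0/h$ gives
$$h^3\cE(U,\kappa)\leq\int_{K_0}\cP\big((1+\eps)V_++3\eps,\kappa\big)+O(h)\,\cP(\eps,\kappa).$$
For the converse, we tile $\R^3$ with cubes of side $L'_\eps$. In each cube on which $\min U\geq\eps$, we put a compactly supported potential which is almost optimal for the chemical potential $\min U$. By superadditivity and~\eqref{eq:uniform},
$$h^3\cE(U,\kappa)\geq(1-\eps)^2\int_{\R^3}\cP\Big(\frac{(V-2\eps)_+}{1+\eps},(1+\eps)^2\kappa\Big).$$
By~\eqref{eq:doubling}, the convex function $\mu\mapsto\cP(\mu,\kappa)/\gp(\kappa)$ lies between $\mu^{5/2}$ and $\mu^4$. It is therefore locally Lipschitz, uniformly in $\kappa$. Both bounds are thus equal to $\int\cP(V_+,\kappa)+O(\eps)\gp(\kappa)$ for $h$ small. Since $\int\cP(V_+,\kappa)\geq\gp(\kappa)\int\min(V_+^{5/2},V_+^4)$, this proves $(ii)$.

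The functionals $V\mapsto h^3\cE(V(h\,\cdot),\kappa)$ and $V\mapsto\int\cP(V_+,\kappa)$ are convex. By Theorem~\ref{thm:LLS} and $(i)$, they are bounded on the bounded sets of $L^{5/2}\cap L^4$, uniformly in $h$ and in $\kappa\geq\kappa_0$. Hence they are uniformly Lipschitz on these sets, and $(iii)$ follows from $(ii)$ by density.\qed

\section{Proof of Theorem~\ref{thm:threshold}}

\subsubsection*{Step 1: Reduction to periodic fields}
From now on, $A$ is smooth and periodic with respect to a cubic lattice. We denote by $\tau$ the trace per unit volume on periodic operators, and we set
$$R(A):=\tau\big((1-H_A)_+\big)=\max_{0\leq\gamma\leq1}\tau\big((1-H_A)\gamma\big).$$
We will prove the following.

\begin{prop}[Periodic fields]\label{prop:periodic}
There is a constant $C$, independent of $A$ and of its period, such that $R(A)\leq\gp_0+C\av{|B|^2}$.
\end{prop}

Let us deduce the theorem. In the situation of Lemma~\ref{lem:reflect}, filling each cube with Dirichlet states gives $R(\tilde A)\geq L^{-3}(\cR_{Q_L}(1,A)-\eta)$. Hence $\gp(\kappa)=\gp_0$ for $\kappa\geq C$. Since $\gp$ is continuous and non-increasing, $\{\gp=\gp_0\}$ is a closed half-line, and~\eqref{eq:BLY} follows by scaling. For the lower bound on $\kappa_c$, take a constant field with $|B|=4/5$ in a large cube. The lowest Landau band contributes
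$$\frac{|B|}{2\pi}\int_\R(1-\xi^2)_+\frac{d\xi}{2\pi}=\frac4{15\pi^2}$$
per unit volume. Thus $\gp(\kappa)\geq2\gp_0-16\kappa/25$, which gives $\kappa_c\geq5/(24\pi^2)$.

We fix some notation for the proof of Proposition~\ref{prop:periodic}. We drop the index $A$ and set
$$M:=1+\|B\|_{L^\infty},\qquad \gamma:=\1(H<1).$$
We also fix an even function $\phi_1\in C_c^\infty$, supported in the unit ball, with $\phi_1\geq0$ and $\int\phi_1=1$. For a number $\ell\geq2$ to be chosen in Step 5, we let
$$\phi=\ell^{-3}\phi_1(\cdot/\ell),\qquad \Lambda f:=f-\phi*f.$$
The symbol $C_M$ stands for a quantity of the form $CM^s$, where $C$ may depend on $\ell$ but \emph{the exponent $s$ is universal}.

In each Bloch fiber we choose an orthonormal basis of eigenfunctions of $D$, with eigenvalues $\lambda_n$, and we write $e_n=\lambda_n^2$. Sums over $n$, or over pairs $(m,n)$, include the integration $dk/(2\pi)^3$ over the Brillouin zone, so that $\tau(X)=\sum_nX_{nn}$. We let $|\Pi_{mn}|^2=\sum_{j}|(\Pi_j)_{mn}|^2$ and
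\begin{equation}\label{eq:S}
\boxed{S:=\sum_{e_m<1\leq e_n}(e_n-e_m)\,|\Pi_{mn}|^2.}
\end{equation}
The derivation $\dd_j=i[\Pi_j,\cdot\,]$ acts as $\partial_j$ on multiplication operators. With $B_{jk}=\partial_jA_k-\partial_kA_j$, we have
\begin{equation}\label{eq:F}
\dd_jD=F_j:=\sum_k\sigma_kB_{jk},\qquad\sum_jF_j^2=2|B|^2,\qquad\sum_j\dd_jF_j=-\sigma\cdot\curl B.
\end{equation}
Finally, Lemma~\ref{lem:local} in the appendix gives, for $\psi\geq0$,
\begin{equation}\label{eq:density}
\tr_{\C^2}\psi(H)(x,x)\leq C_M\sup_{e\geq0}\,(1+e^2)\psi(e).
\end{equation}

\subsubsection*{Step 2: A sum rule for the energy}
The next estimate uses a trace identity of the type introduced by Harrell and Stubbe~\cite{HS,Stubbe}. Such identities give sharp inequalities for eigenvalue moments of order two. For the first moment there is a term of the wrong sign, which we bound by $S$.

\begin{lemma}[Bound on the energy]\label{lem:sumrule}
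We have $R(A)\leq\gp_0+S/4+C_M\av{|B|^2}$.
\end{lemma}

\begin{proof}
Let $g(e)=(1-e)_+-c\,\exp(-e/M)$, where $c$ is chosen so that $\int_0^\infty g(e)\sqrt e\,de=0$. This means that $2c\,(M/4\pi)^{3/2}=\gp_0$. The Golden-Thompson inequality in each fiber and the diamagnetic inequality~\cite{Simon} give
$$\tau\big(\exp(-H/M)\big)\leq(M/4\pi)^{3/2}\av{2\cosh(|B|/M)}.$$
Since $|B|\leq M$, we obtain
\begin{equation}\label{eq:GT}
R(A)\leq\tau\big(g(H)\big)+\gp_0+\gp_0\av{|B|^2}.
\end{equation}

The function $f(e)=\int_0^1g(te)\sqrt t\,dt$ solves $\frac32f+ef'=g$. By the choice of $c$, it equals $c\int_1^\infty\exp(-te/M)\sqrt t\,dt$ for $e\geq1$. It is $C^1$, its second derivative jumps by $1$ at $e=1$, and away from this point its derivatives of order at most three are bounded by $C_M\exp(-e/M)$.

Let $f^{[1]}(e,e')=(f(e)-f(e'))/(e-e')$, extended by continuity. Let $\tilde f$ be the decaying primitive of $f$, and let $H(k)=(\Pi+k)^2+\sigma\cdot B$ be the Bloch fibers. The function $k\mapsto\tr\tilde f(H(k))$ is periodic, so its Laplacian has zero integral. By second-order perturbation theory, applied first to a mollification of $f$, this reads
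$$6\,\tau\big(f(H)\big)+4\sum_{m,n}f^{[1]}(e_m,e_n)|\Pi_{mn}|^2=0.$$
On the other hand, $\sum_{m,n}f'(e_m)|\Pi_{mn}|^2=\tau\big(f'(H)(H-\sigma\cdot B)\big)$. Combining the two identities, we find
\begin{equation}\label{eq:sumrule}
\tau\big(g(H)\big)=\sum_{m,n}\Phi(e_m,e_n)|\Pi_{mn}|^2+\tau\big(f'(H)\,\sigma\cdot B\big).
\end{equation}
Here $\Phi$ is symmetric, vanishes on the diagonal, and is given for $e<e'$ by the error in the trapezoidal rule:
$$\Phi(e,e')=\frac{f'(e)+f'(e')}2-f^{[1]}(e,e')=\int_e^{e'}\frac{(x-e)(e'-x)}{2(e'-e)}f'''(x)\,dx.$$

The Dirac mass of $f'''$ at $x=1$ contributes only when $e<1<e'$, and then by at most $(e'-e)/8$. Its total contribution to~\eqref{eq:sumrule} is at most $S/4$. The rest of $f'''$ contributes at most $C_M\min(1,e'-e)^2\exp(-e/M)$ to $\Phi$. For $e_m\leq e_n$ we have
$$\min(1,e_n-e_m)\leq(1+2|\lambda_m|)\,|\lambda_n-\lambda_m|,$$
and $|\lambda_n-\lambda_m|\,|(\Pi_j)_{mn}|=|(F_j)_{mn}|$ by~\eqref{eq:F}. The corresponding sum is thus bounded by $C_M\tau\big((1+H)\exp(-H/M)|B|^2\big)$, hence by $C_M\av{|B|^2}$ thanks to~\eqref{eq:density}.

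For the last term in~\eqref{eq:sumrule}, we use $4i\,\sigma\cdot B=\sum\epsilon_{jkl}[\sigma_j,\sigma_kB_l]$ to write
$$4i\,\tau\big(f'(H)\sigma\cdot B\big)=\sum_{j,k,l}\epsilon_{jkl}\,\tau\big([f'(H),\sigma_j]\,\sigma_kB_l\big).$$
Since $[H,\sigma_j]=[\sigma\cdot B,\sigma_j]$ and $f'$ is Lipschitz,
$$\big|[f'(H),\sigma_j]_{mn}\big|\leq C_M\big(\exp(-e_m/M)+\exp(-e_n/M)\big)\big|[\sigma\cdot B,\sigma_j]_{mn}\big|.$$
The Cauchy-Schwarz inequality and~\eqref{eq:density} give the bound $C_M\av{|B|^2}$. We conclude using~\eqref{eq:GT}.
\end{proof}

\subsubsection*{Step 3: A sum rule for the current}
By antisymmetry, the pairs with $e_m,e_n<1$ can be added to the sum~\eqref{eq:S}. This gives $2S=\sum_j\tau(\gamma\,\dd_j^2H)$. By~\eqref{eq:F} we have $\sum_j\dd_j^2H=4|B|^2-\{D,\sigma\cdot\curl B\}$, hence
\begin{equation}\label{eq:TRK}
S=2\,\tau\big(\gamma|B|^2\big)-\tau\big(\gamma D\,\sigma\cdot\curl B\big).
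\end{equation}
The last term is a first variation of the energy. Indeed, taking $\gamma$ as a trial state for $A+a$, we get
\begin{equation}\label{eq:variation}
R(A+a)\geq R(A)-2\,\tau(\gamma D\,\sigma\cdot a)-\tau(\gamma|a|^2).
\end{equation}

\subsubsection*{Step 4: The oscillating part of the current}
For $T\in\{2^{-1},2^{-2},\dots\}$, we introduce the energy window
$$\Theta_T:=\1\big(|H-1|\leq T\big).$$
A bounded periodic operator $K$ with $K=\Theta_{1/2}K\Theta_{1/2}$ has a smooth kernel. We write
$$\rho_K(x):=K(x,x),\qquad K_T:=\Theta_TK\Theta_T-\Theta_{T/2}K\Theta_{T/2}.$$
The next estimate is the one that uses the curvature of the Fermi sphere. It is proved in Section~\ref{sec:density}.

\begin{prop}[Oscillations of the density]\label{prop:density}
Let $K$ be as above, with $\|K\|\leq1$. Assume that $\tau(K_T^*K_T)\leq\mathcal S/T$ for all $T$. Then
$$\av{|\Lambda\rho_K|^2}\leq C_M\big(\mathcal S+\av{|B|^2}\big).$$
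\end{prop}

\begin{cor}[Bound on the current]\label{cor:current}
We have
$$\big|\tau\big(\gamma D\,\sigma\cdot\Lambda\curl B\big)\big|\leq S/2+C_M\av{|B|^2}.$$
\end{cor}

\begin{proof}
Let $Y^j=(\dd_j\gamma)D$. By~\eqref{eq:F} and the cyclicity of $\tau$, the trace in the statement equals
$$\sum_j\tau\big(\dd_j(\gamma D)\,\Lambda F_j\big)=\sum_j\tau\big(Y^j\Lambda F_j\big)+\sum_j\tau\big(\gamma F_j\,\Lambda F_j\big).$$
The last sum is bounded by $C_M\av{|B|^2}$. The matrix element $Y^j_{mn}$ vanishes unless exactly one of $e_m,e_n$ is smaller than $1$, and then $|Y^j_{mn}|=|\lambda_n|\,|(\Pi_j)_{mn}|$.

Let $K=\Theta_{1/2}Y^j\Theta_{1/2}$. The non-zero elements of $Y^j-K$ satisfy $|e_m-e_n|\geq(1+e_n)/5$. By the Cauchy-Schwarz inequality and~\eqref{eq:density},
$$\big|\tau\big((Y^j-K)\Lambda F_j\big)\big|\leq C\,S^{1/2}\,\tau\big(\gamma(\Lambda F_j)^2\big)^{1/2}\leq C_MS^{1/2}\av{|B|^2}^{1/2}.$$
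Next, $\|K\|\leq C\|\Pi_j\Theta_{1/2}\|\leq C_M$. The non-zero elements of $K_T$ satisfy $|e_m-e_n|>T/2$, so that $\tau(K_T^*K_T)\leq CS/T$. Proposition~\ref{prop:density} therefore gives
$$\big|\tau(K\Lambda F_j)\big|=\big|\av{\tr_{\C^2}(F_j\,\Lambda\rho_K)}\big|\leq C_M\av{|B|^2}^{1/2}\big(S+\av{|B|^2}\big)^{1/2}.$$
We conclude by Young's inequality.
\end{proof}

\subsubsection*{Step 5: The backward flow}
We can now prove Proposition~\ref{prop:periodic} for bounded fields, in the form
\begin{equation}\label{eq:bounded}
R(A)\leq\gp_0+C\big(1+\|B\|_{L^\infty}\big)^s\av{|B|^2}.
\end{equation}
After a periodic gauge transformation we may assume that $\dv A=0$. We solve
$$\partial_tA(t)=-(\Delta\phi)*A(t)=\phi*\curl B(t),\qquad A(0)=A.$$
The generator is bounded on every $L^p$ and every $C^k$ space of periodic functions, with a norm at most $\nu=\ell^{-2}\|\Delta\phi_1\|_{L^1}$. Thus $A(t)$ is smooth and
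\begin{equation}\label{eq:growth}
M(t)\leq e^{\nu t}M,\qquad\av{|B(t)|^2}\leq e^{2\nu t}\av{|B|^2}.
\end{equation}

Let $y(t)=R(A(t))-\gp_0$. It is locally Lipschitz, by~\eqref{eq:variation}. We write $\phi*\curl B=\curl B-\Lambda\curl B$ and apply successively \eqref{eq:variation}, \eqref{eq:TRK}, Corollary~\ref{cor:current} and Lemma~\ref{lem:sumrule} to $A(t)$. For almost every $t$, this gives
\begin{align*}
y'(t)&\geq2S-4\,\tau\big(\gamma|B(t)|^2\big)+2\,\tau\big(\gamma D\,\sigma\cdot\Lambda\curl B(t)\big)\\
&\geq S-C_{M(t)}\av{|B(t)|^2}\;\geq\;4y(t)-C\,M(t)^s\av{|B(t)|^2}.
\end{align*}
Increasing $s$ if necessary, we also have $y(t)\leq\tau(\gamma)\leq CM(t)^s$ by~\eqref{eq:density}. Since $s$ does not depend on $\ell$, we can now fix $\ell$ so that $(s+2)\nu\leq1$. Then~\eqref{eq:growth} yields
$$y(0)\leq e^{-4t}y(t)+CM^s\av{|B|^2}\int_0^te^{-3t'}dt',$$
and $e^{-4t}y(t)\leq CM^se^{-3t}$. Letting $t\to\infty$ proves~\eqref{eq:bounded}.

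\subsubsection*{Step 6: Unbounded fields}
It remains to remove the dependence on $\|B\|_{L^\infty}$. We use the Lipschitz truncation of Acerbi and Fusco~\cite{AF}, together with the periodic form of Theorem~\ref{thm:LLS},
\begin{equation}\label{eq:LLSper}
\tau\big((U-H)_+\big)\leq C\av{U_+^{5/2}}+C\av{|B|^2}^{3/4}\av{U_+^4}^{1/4}.
\end{equation}
This form follows by cutting off the periodic state and the potentials outside a large cube. We write $\bB_r(x)$ for the ball of center $x$ and radius $r$.

Assume that $\dv A=0$, so that $\av{|\nabla A|^2}=\av{|B|^2}$. Let $\Sigma$ be the set where the Hardy-Littlewood maximal function of $|\nabla A|$ exceeds $1$. Then $\av{\1_\Sigma}\leq C\av{|B|^2}$. If $\Sigma=\R^3$, then $\av{|B|^2}\geq1/C$ and the result follows from~\eqref{eq:LLSper} with $U=1$. Otherwise, $A$ is $C$-Lipschitz on the complement of $\Sigma$. Its McShane extension $A'$ is periodic, with $|\nabla A'|\leq C$. The difference $a=A-A'$ and its gradient vanish almost everywhere outside $\Sigma$, hence
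$$\av{|\nabla a|^2}+\av{|\nabla A'|^2}\leq C\av{|B|^2}.$$
Applying~\eqref{eq:bounded} to mollifications of $A'$, we obtain $R(A')\leq\gp_0+C\av{|B|^2}$. It is therefore enough to show that $R(A)\leq R(A')+C\av{|B|^2}$.

Let
$$Z=\Big\{x:\int_{\bB_3(x)}\big(|\nabla A|^2+\1_\Sigma\big)\geq1\Big\},\qquad Z^+=\{x:\dist(x,Z)\leq1\}.$$
Markov's inequality gives $\av{\1_{Z^+}}\leq C\av{|B|^2}$. Outside $Z$, the density $\rho(x)=\tr_{\C^2}\gamma(x,x)$ is bounded by a universal constant, by Lemma~\ref{lem:local}. For $x\notin Z$, the function $a$ vanishes on more than half of $\bB_3(x)$. The Poincar\'e and Cauchy-Schwarz inequalities then give
$$\int_{\bB_3(x)}\big(|a|+|a|^2\big)\leq C\int_{\bB_3(x)}\big(|\nabla a|^2+\1_\Sigma\big).$$
Covering the complement of $Z$ by such balls with bounded overlap, we get
\begin{equation}\label{eq:a}
\av{(1-\1_Z)(|a|+|a|^2)}\leq C\av{|B|^2}.
\end{equation}

Let $\chi$ and $\bar\chi$ be the sine and the cosine of $\frac\pi2\min(\dist(\cdot,Z),1)$. The IMS formula reads
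$$R(A)=\tau\big((1-H)\chi\gamma\chi\big)+\tau\big((1-H)\bar\chi\gamma\bar\chi\big)+\av{(|\nabla\chi|^2+|\nabla\bar\chi|^2)\rho}.$$
The gradients vanish almost everywhere outside $Z^+\setminus Z$, so the last term is at most $C\av{|B|^2}$. The same bound holds for the second term, by~\eqref{eq:LLSper} with $U=\1_{Z^+}$. For the first term we use
$$|D_{A'}\chi u|^2\leq|D_A\chi u|^2+C\chi\big(|a|+|a|^2\big)\big(|u|^2+|D_Au|^2\big).$$
Since $D\gamma D\leq\gamma$, the density of $D\gamma D$ is at most $\rho$. Taking $\chi\gamma\chi$ as a trial state for $A'$ and using~\eqref{eq:a}, we find $\tau((1-H)\chi\gamma\chi)\leq R(A')+C\av{|B|^2}$. This proves Proposition~\ref{prop:periodic}, hence Theorem~\ref{thm:threshold}.\qed

\section{Oscillations of the density: proof of Proposition~\ref{prop:density}}\label{sec:density}

In this section we let
\begin{equation}\label{eq:b}
b(x):=\|B\|_{L^2(\bB_3(x))},\qquad w_T:=b\,\1(b>T),
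\end{equation}
so that $b\leq CM$ and $\av{b^2}=C\av{|B|^2}$. Lemma~\ref{lem:Morawetz} in the appendix states that
\begin{equation}\label{eq:Morawetz}
|u(z)|^2+\frac1L\int_{\bB_{2L}(z)}\big(|u|^2+|\Pi u|^2\big)\leq C_M\int_{\R^3}(T+w_T)|u|^2
\end{equation}
for all $u\in\ran\Theta_T\subset L^2(\R^3,\C^2)$, all $z\in\R^3$ and all $L\geq1$. Without the term $w_T$, this is the behavior of free waves. We first remove the states for which this term matters.

\subsubsection*{Exceptional states}
Let $G_T\leq\Theta_T$ be the spectral projection on $[0,T]$ of the periodic operator $\Theta_Tw_T\Theta_T$, acting in $\ran\Theta_T$. On $\ran G_T$, the right side of~\eqref{eq:Morawetz} is at most $C_MT\|u\|^2$. In particular,
\begin{equation}\label{eq:good}
|\rho_{G_TXG_T}(x)|\leq C_MT\|X\|
\end{equation}
for every bounded periodic operator $X$.

The remaining states are few. Let $G'=\Theta_T-G_T$ and $Y=G'(G'w_TG')^{-1/2}$, where the inverse is taken in $\ran G'$. For $u=Yv$ we have $T\|u\|^2\leq\int w_T|u|^2\leq\|v\|^2$. Hence~\eqref{eq:Morawetz} gives $|YY^*(x,x)|\leq C_M$, and
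$$\tau(G')=\tau(Y^*w_TY)\leq C_M\av{w_T}.$$
Since $\av{|\rho_X|}\leq C\tau(|X|)$, it follows that
\begin{equation}\label{eq:bad}
\av{|\rho_X-\rho_{G_TXG_T}|}\leq C_M\|X\|\av{w_T}\qquad\text{whenever }X=\Theta_TX\Theta_T.
\end{equation}

\subsubsection*{Comparison with free waves}
For $X=G_TXG_T$, the pointwise bound~\eqref{eq:Morawetz} only gives $\av{|\rho_X|^2}\leq C_MT\tau(X^*X)$, which cannot be summed over the scales $T$. For the oscillating part we gain a power of $T$.

\begin{lemma}[Gain from the curvature of the Fermi sphere]\label{lem:gain}
If $X=G_TXG_T$ is periodic and $\|X\|\leq2$, then
$$\av{|\Lambda\rho_X|^2}\leq C_M\,T^{9/8}\big(\tau(X^*X)+\av{|B|^2}\big).$$
\end{lemma}

\begin{proof}
Let $L=\ell\,T^{-1/8}$, so that $L\geq\ell\geq2$ and $LT\leq\ell$. Fix a real $\chi\in C_c^\infty(\bB_1(0))$ with $\int\chi^2=1$, and let $\chi_z(x)=L^{-3/2}\chi((x-z)/L)$. We have $\Lambda\rho_X=\int\Lambda(\chi_z^2\rho_X)\,dz$, and the integrand is supported in $\bB_{2L}(z)$. Therefore
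\begin{equation}\label{eq:partition}
\av{|\Lambda\rho_X|^2}\leq CL^3\,\big\langle\|\Lambda(\chi_z^2\rho_X)\|^2_{L^2}\big\rangle_z,
\end{equation}
where $\av{\cdot}_z$ is the average over $z$.

As in~\cite{GLS}, we write $A=A_z+\nabla\theta_z$ in the Poincar\'e gauge centered at $z$:
$$A_z(z+x)=-x\times\int_0^1B(z+tx)\,t\,dt,\qquad\theta_z(z+x)=x\cdot\int_0^1A(z+tx)\,dt.$$
Minkowski's inequality gives $\av{|A_z(z+x)|^2}_z\leq|x|^2\av{|B|^2}$. We call $z$ \emph{regular} if
$$L^2\int_{\bB_L(z)}|A_z|^2\leq1.$$
By Markov's inequality, the other points have a density at most $CL^7\av{|B|^2}$. For these points, \eqref{eq:good} gives $\|\Lambda(\chi_z^2\rho_X)\|^2_{L^2}\leq C_MT^2L^{-3}$. Their contribution to~\eqref{eq:partition} is thus at most
\begin{equation}\label{eq:irregular}
C_MT^2L^7\av{|B|^2}\leq C_MT^{9/8}\av{|B|^2}.
\end{equation}

For a regular $z$ we introduce
$$\cA_z:=\omega(-i\nabla)\,e^{i\theta_z}\chi_z\,G_T,\qquad\omega(p):=1+L\big||p|-1\big|.$$
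Let $u\in\ran G_T$ and $v_\pm=(1\pm D)u/2$. Then $u=v_++v_-$ and $(D\mp1)v_\pm=\pm(H-1)u/2$. We have $||p|-1|\leq|\sigma\cdot p\mp1|$ as matrices, and
$$(-i\sigma\cdot\nabla\mp1)e^{i\theta_z}\chi_zv_\pm=e^{i\theta_z}\big(\chi_z(D\mp1)-i\sigma\cdot\nabla\chi_z-\chi_z\,\sigma\cdot A_z\big)v_\pm.$$
In the last term we use that $z$ is regular, and we bound $v_\pm$ uniformly on $\bB_L(z)$ by Lemma~\ref{lem:local}. This gives
$$\|\cA_zu\|^2\leq\frac{C_M}{L^3}\int_{\bB_{2L}(z)}\Big(|u|^2+|Du|^2+L^2|(H-1)u|^2+|(H-1)Du|^2\Big).$$
We draw two consequences, both using $LT\leq\ell$. The first follows from~\eqref{eq:Morawetz} and the second from an integration over $z$:
\begin{equation}\label{eq:Az}
\|\cA_z\|^2\leq C_M\frac T{L^2},\qquad\int_{z\text{ regular}}\cA_z^*\cA_z\,dz\leq C_M.
\end{equation}

The function $\chi_z^2\rho_X$ is the diagonal of the kernel of
$$e^{i\theta_z}\chi_zX\chi_ze^{-i\theta_z}=\omega(-i\nabla)^{-1}\cA_zX\cA_z^*\,\omega(-i\nabla)^{-1}.$$
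Its Fourier transform at $q$ is the integral over $p$ of the momentum-space kernel at $(p+q,p)$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:CS}
\|\Lambda(\chi_z^2\rho_X)\|_{L^2}^2\leq C\sup_q\Big(\min(1,|q|^2)\,\big(\omega^{-2}*\omega^{-2}\big)(q)\Big)\,\|\cA_zX\cA_z^*\|^2_{\rm HS},
\end{equation}
since the symbol of $\Lambda$ is bounded by $\min(2,\ell|q|)$.

To estimate the convolution, we split $\omega^{-2}=\alpha+\alpha'$, where $\alpha$ is the restriction to $|p|\leq2$. In bipolar coordinates,
$$\alpha*\alpha(q)\leq\frac{2\pi}{|q|}\Big(\int_0^2\frac{r\,dr}{(1+L|r-1|)^2}\Big)^2\leq\frac C{L^2|q|}.$$
Moreover $\|\alpha\|_{L^1}\leq C/L$ and $\|\alpha'\|_{L^\infty}+\|\alpha'\|_{L^2}\leq C/L^2$. The supremum in~\eqref{eq:CS} is therefore at most $C/L^2$.

We now use $\|\cA_zX\cA_z^*\|_{\rm HS}\leq\|\cA_z\|\,\|\cA_zX\|_{\rm HS}$. By periodicity and~\eqref{eq:Az},
$$\big\langle\1(z\text{ regular})\,\|\cA_zX\|^2_{\rm HS}\big\rangle_z=\tau\Big(X^*\int_{z\text{ regular}}\cA_z^*\cA_z\,dz\;X\Big)\leq C_M\tau(X^*X).$$
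The regular points thus contribute to~\eqref{eq:partition} at most
$$C_M\,L^3\cdot L^{-2}\cdot TL^{-2}\,\tau(X^*X)\leq C_MT^{9/8}\tau(X^*X).$$
Together with~\eqref{eq:irregular}, this proves the lemma.
\end{proof}

\subsubsection*{Summation over the scales}
We conclude with a layer-cake argument in the spirit of~\cite{Rumin,FLLS}. All the sums are over dyadic numbers not larger than $1/2$. Let
$$g:=\sum_T\big|\Lambda\rho_{G_TK_TG_T}\big|.$$
By Lemma~\ref{lem:gain} and the assumption on $K_T$,
$$\av{g^2}^{1/2}\leq C_M\sum_TT^{1/16}\big(\mathcal S+\av{|B|^2}\big)^{1/2}\leq C_M\big(\mathcal S+\av{|B|^2}\big)^{1/2}.$$
It remains to estimate $r:=(|\Lambda\rho_K|-g)_+$. For each dyadic $t$ we write
$$K=\Theta_tK\Theta_t+\sum_{T>t}K_T.$$
We compress the first term by $G_t$, and each $K_T$ by $G_T$. The operator $\Lambda$ is bounded on $L^1$ and on $L^\infty$. Hence~\eqref{eq:good} and~\eqref{eq:bad} give
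$$\av{(r-C_1t)_+}\leq C_M\sum_{T\geq t}\av{w_T}$$
for a constant $C_1$ of type $C_M$. By~\eqref{eq:density}, we may increase $C_1$ so that $r\leq C_1$. At a point where $r>0$, there is then a dyadic $t\leq1/2$ with $r/4<C_1t\leq r/2$, and for this $t$ we have $r^2\leq8C_1t\,(r-C_1t)_+$. Therefore
$$\av{r^2}\leq C_M\sum_tt\sum_{T\geq t}\av{w_T}\leq C_M\Big\langle b\sum_{T<b}T\Big\rangle\leq C_M\av{b^2}.$$
This completes the proof of Proposition~\ref{prop:density}.\qed

\appendix
\section{Local estimates for the Pauli operator}

We prove here the two estimates used above. The potential $A$ is smooth and periodic, and $b$ and $w_T$ are defined in~\eqref{eq:b}.

\begin{lemma}[Local regularity]\label{lem:local}
For every smooth $u$ and every $x\in\R^3$,
$$\sup_{\bB_1(x)}|u|^2+\int_{\bB_1(x)}|\Pi u|^2\leq C\big(1+b(x)\big)^7\int_{\bB_2(x)}\big(|u|^2+|Hu|^2\big).$$
Consequently, $\tr_{\C^2}\psi(H)(x,x)\leq C(1+b(x))^7\sup_{e\geq0}(1+e^2)\psi(e)$ for $\psi\geq0$.
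\end{lemma}

\begin{proof}
Kato's inequality gives $-\Delta|u|\leq|B||u|+|Hu|$. Let $y\in\bB_{3/2}(x)$ and $r=(1+b(x))^{-2}/2$, so that $r^{1/2}\|B\|_{L^2(\bB_r(y))}\leq1$. The local boundedness of subsolutions~\cite[Thm.~4.1]{HanLin}, rescaled to $\bB_r(y)$, gives
$$|u(y)|^2\leq C\int_{\bB_r(y)}\big(r^{-3}|u|^2+r|Hu|^2\big).$$
This is the first bound. For the second, we test $\Pi^2u=Hu-\sigma\cdot Bu$ against $\theta^2u$, where $\theta$ is a cut-off supported in $\bB_{3/2}(x)$, and we use $\int\theta^2|B||u|^2\leq Cb(x)\sup|\theta u|^2$. The last assertion follows by taking $u=\psi(H)^{1/2}v$.
\end{proof}

The next lemma relies on the Morawetz multiplier, in the form used by Perthame and Vega~\cite{PV} and, with a magnetic field, by Fanelli and Vega~\cite{FV}. No smallness of the field is needed, since we keep the magnetic term on the right side.

\begin{lemma}[Morawetz estimate]\label{lem:Morawetz}
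Inequality~\eqref{eq:Morawetz} holds for all $0<T\leq1/2$, $u\in\ran\Theta_T$, $z\in\R^3$ and $L\geq1$.
\end{lemma}

\begin{proof}
The function $u$ belongs to all the Sobolev spaces $H^k(\R^3)$. Let
$$g=(\Pi^2-1)u=(H-1)u-\sigma\cdot Bu,\qquad\mathfrak m=\int\big(|(H-1)u|+|B||u|\big)\big(|u|+|\Pi u|\big).$$
Let $\varphi(x)=(L^2+|x-z|^2)^{1/2}$ and $\mathcal M=\nabla\varphi\cdot\Pi-\frac i2\Delta\varphi$. This operator is symmetric, and
$$i[\Pi^2,\mathcal M]=2\sum_{j,k}\Pi_j(\partial_j\partial_k\varphi)\Pi_k-\frac12\Delta^2\varphi+\sum_{j,k}\big\{\Pi_j,B_{jk}\partial_k\varphi\big\}.$$
We have $|\nabla\varphi|\leq1$, $|\Delta\varphi|\leq3$ and $\Delta^2\varphi=-15L^4\varphi^{-7}\leq0$. The Hessian of $\varphi$ is at least $L^2\varphi^{-3}$. The expectation of the commutator in the state $u$ is at most $2|\langle g,\mathcal Mu\rangle|$. Hence
$$\int_{\bB_{4L}(z)}|\Pi u|^2\leq CL\,\mathfrak m.$$
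Next, take a cut-off $\theta$ supported in $\bB_{4L}(z)$ and equal to $1$ on $\bB_{2L}(z)$, with $0\leq\theta\leq1$ and $|\nabla\theta|\leq1$. Testing $u=\Pi^2u-g$ against $\theta^2u$ gives
$$\frac12\int\theta^2|u|^2\leq3\int_{\bB_{4L}(z)}|\Pi u|^2+\int|g||u|\leq CL\,\mathfrak m.$$
With $L=1$, Lemma~\ref{lem:local} then gives $|u(z)|^2\leq C_M(\mathfrak m+T^2\|u\|^2)$.

It remains to bound $\mathfrak m$. The part which contains $(H-1)u$ is at most $C_MT\|u\|^2$. For the other part, Lemma~\ref{lem:local} gives
$$\int_{\bB_1(x)}|B||u|\big(|u|+|\Pi u|\big)\leq C_M\int_{\bB_2(x)}b\,\big(|u|^2+|(H-1)u|^2\big),$$
because $\|B\|_{L^2(\bB_1(x))}\leq b(y)$ for all $y\in\bB_2(x)$. We integrate over $x$, and use $b\leq T+w_T$ in the first term and $b\leq CM$ in the second. This yields $\mathfrak m\leq C_M\int(T+w_T)|u|^2$, as required.
\end{proof}

\end{document}
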